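\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\OO}{\mathrm O}
\newcommand{\e}{\mathrm e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{On the semisimple part of the fundamental group\\ of a complete affine manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Auslander's conjecture says that the fundamental group of a closed
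complete affine manifold is virtually polycyclic. We bound the possible
failure of this conjecture, in all dimensions and for arbitrary linear
holonomy. Let a finitely generated group act properly discontinuously on
$\bbR^n$ by affine maps, each having at most $m$ eigenvalues off the unit
circle. Then a subgroup of finite index has a polycyclic normal subgroup
with quotient of geometric dimension at most $14m$, whatever $n$ is. If a
flat metric of signature $(p,q)$ is preserved, the bound is $3p$. Both
bounds are optimal up to a constant factor. In particular, a closed
complete flat manifold of signature $(p,q)$ with $q>2p$ has zero simplicial
volume, and its fundamental group has an infinite abelian normal subgroup.
The main step is the inequality $\gd\Gamma\le p(1+2\delta)$ between the
dimension and a critical exponent of an arbitrary torsion-free discrete
subgroup of $\OO(p,q)$. It is proved by Morse theory and a Clifford algebra
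estimate.
\end{abstract}

A complete affine manifold is a quotient $V/\Gamma$, where $V=\bbR^n$ and
$\Gamma$ is a group of affine transformations acting freely and properly
discontinuously. The known closed examples come, up to finite coverings,
from complete left-symmetric algebras. Such an algebra defines a simply
transitive group of affine transformations, which is solvable, and $\Gamma$
is a lattice in this group. These algebras have a structure theory; in
particular, they admit a canonical root decomposition \cite{Gi}. By
\cite{FG}, they account for all closed complete affine manifolds with
virtually polycyclic fundamental group. Auslander's conjecture \cite{Au}
states that there are no other closed examples.

The conjecture is known for $n\le 6$ \cite{FG,To,AMS6}, for linear parts in
a group of real rank one \cite{GM}, and for groups preserving a flat metric
of signature $(p,q)$ with $p\le2$ \cite{GK,AMS2}. Without compactness the
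statement is false: Margulis \cite{Ma} constructed proper actions of free
groups on $\bbR^{1,2}$.

We ask how large the nonsolvable part of $\Gamma$ can be. Its size is
measured by the \emph{geometric dimension} $\gd$, the least dimension of an
aspherical CW complex with the given fundamental group. Suppose that
$\Gamma$ is finitely generated and that the linear part of each element has
at most $m$ eigenvalues off the unit circle, counted with multiplicity.
By the main result (Theorem~\ref{main}), a subgroup $\Gamma_0$ of finite
index has a polycyclic normal subgroup $P$ such that
\begin{equation}\label{bounds}
\gd(\Gamma_0/P)\le 14m,\qquad\text{and}\qquad
\gd(\Gamma_0/P)\le 3p\quad\text{in signature }(p,q).
\end{equation}
For a closed manifold the conjecture predicts that $P$ has Hirsch length
$n$; we obtain at least $n-14m$, respectively $q-2p$. No assumption is made
on the Zariski closure of $\Gamma$ or on its unipotent radical. We know of
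no earlier bound independent of $n$ for general $m$, or for $p\ge3$. The
conjecture itself is not proved here. For closed manifolds the estimates
give nothing when $n\le 14m$, respectively $q\le 2p$.

The proof compares dimension with growth. For Kleinian groups, Kapovich
\cite{Ka} bounded the homological dimension relative to the cusps by the
critical exponent plus one, using the natural maps of Besson, Courtois and
Gallot. Connell, McReynolds and Wang \cite{CMW} developed this approach for
the gradient flow of the Patterson--Sullivan potential, also in higher
rank. Those arguments contract volumes, and so they estimate traces of
Hessians. We use a similar potential but estimate its Morse index, as
Andreotti and Frankel did for Stein manifolds. The resulting bound is
linear in the rank and requires no hypothesis on cusps or injectivity
radius.

Section~1 contains the matrix inequality behind the index estimate. In
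Section~2 we bound the dimension of a discrete linear group by its critical
exponent. In Section~3 we show that proper discontinuity of an affine
action bounds this exponent. Section~4 contains the proof of
(\ref{bounds}) and the consequences for closed manifolds.

For real matrices we put $\ip zy=\Tr(z^Ty)$ and $|y|^2=\ip yy$. The
operator norm is $\|\cdot\|$, and $\sigma_1\ge\sigma_2\ge\dots$ are the
singular values. The linear part of an affine map $g$ is $L(g)$. The linear
map of $\hat V=V\oplus\bbR$ which induces $g$ on the hyperplane
$V\times\{1\}$ is $\hat g$.

\section{An inequality for matrices}

For real $p\times q$ matrices $z,y$ set
\[
D(z,y)=\tfrac12|z^Ty-y^Tz|^2=|z^Ty|^2-\Tr\bigl((z^Ty)^2\bigr).
\]
The form of the next lemma was suggested by the Gill--Massar inequality of
quantum estimation theory \cite{GiMa}. The constant does not depend on $q$
or $r$.

\begin{lemma}\label{cliff}
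For all real $p\times q$ matrices $z_1,\dots,z_r$, $y_1,\dots,y_r$,
\[
\Bigl(\sum_i\ip{z_i}{y_i}\Bigr)^2\le
p\sum_{i,j}\Bigl(\ip{z_i}{y_j}^2+D(z_i,y_j)\Bigr).
\]
\end{lemma}

\begin{proof}
Choose real symmetric $d\times d$ matrices $c_1,\dots,c_q$ with
$c_ac_b+c_bc_a=2\delta_{ab}I$, for instance the left multiplications by the
generators of a Clifford algebra. A product of two or four distinct $c_a$
has zero trace. Hence the matrices $I$ and $c_ac_b$, $a<b$, are mutually
orthogonal, and each has squared norm $d$.

For $v\in\bbR^q$ put $c(v)=\sum v_ac_a$. Let $\mathcal Z$ be the $r\times p$
block matrix whose $(i,l)$ block is $c$ of the $l$th row of $z_i$. Let
$\mathcal Y$ be the $p\times r$ block matrix whose $(l,j)$ block is $c$ of
the $l$th row of $y_j$. Then $\mathcal M=\mathcal{ZY}$ has rank at most $pd$,
and its $(i,j)$ block is
\[
\sum_{a,b}(z_i^Ty_j)_{ab}\,c_ac_b
=\ip{z_i}{y_j}I+\sum_{a<b}(z_i^Ty_j-y_j^Tz_i)_{ab}\,c_ac_b .
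\]
Therefore
\[
\Tr\mathcal M=d\sum_i\ip{z_i}{y_i},\qquad
|\mathcal M|^2=d\sum_{i,j}\bigl(\ip{z_i}{y_j}^2+D(z_i,y_j)\bigr).
\]
It remains to apply the inequality
$(\Tr\mathcal M)^2\le\operatorname{rank}(\mathcal M)\,|\mathcal M|^2$.
\end{proof}

Put $H(z,y)=|y|^2-\Tr\bigl((z^Ty)^2\bigr)$. If $\|z\|<1$ and $y\ne0$, then
\begin{equation}\label{HD}
H(z,y)>D(z,y)\ge0 .
\end{equation}

\begin{proposition}\label{index}
Let $(z_\gamma)$ be a nonempty, at most countable family of $p\times q$
matrices with $\|z_\gamma\|<1$. Let $w_\gamma>0$ be summable weights and
$s>0$. If
\begin{equation}\label{nonneg}
s\sum_\gamma w_\gamma\ip{z_\gamma}y^2\ge\sum_\gamma w_\gamma H(z_\gamma,y)
\end{equation}
for all $y$ in a linear space $\tau$, then $\dim\tau\le p(1+s)$.
\end{proposition}

\begin{proof}
By (\ref{HD}), the form $\sum w_\gamma\ip{z_\gamma}y^2$ is positive definite
on $\tau$. Let $y_1,\dots,y_r$ be an orthonormal basis for it. The functions
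$u_i(\gamma)=\ip{z_\gamma}{y_i}$ are orthonormal in $\ell^2(w)$. Set
$z_i=\sum_\gamma w_\gamma u_i(\gamma)z_\gamma$. Then
$\ip{z_i}{y_j}=\delta_{ij}$. Bessel's inequality, applied to each entry of
$z_\gamma^Ty_j-y_j^Tz_\gamma$, together with (\ref{HD}) and (\ref{nonneg}),
gives
\[
\sum_iD(z_i,y_j)\le\sum_\gamma w_\gamma D(z_\gamma,y_j)\le s
\]
for every $j$. By Lemma~\ref{cliff}, $r^2\le p(r+rs)$.
\end{proof}

\section{Dimension and critical exponent}

Equip $\bbR^p\oplus\bbR^q$ with the form $-|u|^2+|v|^2$. The symmetric space
$X_{p,q}$ of $\OO(p,q)$ consists of the negative definite $p$-planes. Put
$o=\bbR^p$. Each point is a graph $x_z=\{(u,z^Tu)\}$, where $z$ is a
$p\times q$ matrix with $\|z\|<1$. The geodesics through $o$ are the curves
\begin{equation}\label{geod}
x(t)=\exp\Bigl(t\begin{pmatrix}0&y\\ y^T&0\end{pmatrix}\Bigr)\,o .
\end{equation}

Let $x=go$ and $x'=g'o$. The singular values of $g^{-1}g'$ other than $1$
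form at most $p$ pairs $\e^{\pm a_i}$, $a_i>0$. Set
\[
\rho(x,x')=\sum a_i=\log\|\Lambda^p(g^{-1}g')\|,\qquad
F(x,x')=\sum\log\cosh a_i .
\]
Then $\rho$ is an invariant metric with compact closed balls, and
$|F-\rho|\le p\log2$. By the Cartan decomposition, $\e^{F(x,x')}$ is the
modulus of the determinant of the matrix of scalar products between
orthonormal bases of $x$ and $x'$. In particular, $F$ is smooth.

\begin{lemma}\label{deriv}
Along the geodesic (\ref{geod}), the function $f(t)=F(x(t),x_z)$ satisfies
\[
f'(0)=-\ip zy,\qquad f''(0)=H(z,y).
\]
The covariant derivatives of $F(\cdot,x')$ of any fixed positive order are
bounded uniformly in $x'$.
\end{lemma}

\begin{proof}
Let the columns of $\binom AB$ form an orthonormal basis of $x$. Then
\[
F(x,x_z)=\log|\det(A-zB)|-\tfrac12\log\det(I-zz^T).
\]
Near $o$ we may take $A$ close to $I$ and $B$ close to $0$. Since
$\|z\|<1$, this gives the uniform bounds at $o$, and by invariance at every
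point. Along (\ref{geod}) we have $A=I+\frac{t^2}2yy^T+O(t^3)$ and
$B=ty^T+O(t^3)$. The two formulas follow from
$\log\det(I+E)=\Tr E-\frac12\Tr E^2+O(|E|^3)$.
\end{proof}

In Section~4 we shall need an auxiliary second factor, so we include it in
the statement. On a product of two spaces of this type, $\rho$ and $F$
denote the sums of the corresponding functions on the factors.

\begin{theorem}\label{linear}
Let $Y_1\subseteq X_{p,q}$ and $Y_2\subseteq X_{p',q'}$ be connected complete
totally geodesic submanifolds, and let $o\in Y=Y_1\times Y_2$. Let a
torsion-free group $\Gamma$ act properly discontinuously on $Y$, each element
acting as the restriction of an element of $\OO(p,q)\times\OO(p',q')$.
Suppose that $\delta\ge0$ and
\[
\sum_{\gamma\in\Gamma}\e^{-s\rho(o,\gamma o)}<\infty\quad\text{for all }s>\delta .
\]
Then $\gd\Gamma\le p(1+2\delta)+\dim Y_2$.
\end{theorem}

\begin{proof}
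Take $s>2\delta$ so close to $2\delta$ that $p(1+s)$ and $p(1+2\delta)$ have
the same integer part. Let $r$ be this integer part plus $\dim Y_2$. Put
\[
\Phi(x)=\sum_{\gamma\in\Gamma}\e^{-sF(x,\gamma o)},\qquad x\in Y .
\]
By Lemma~\ref{deriv}, the series converges locally uniformly with all
derivatives. Thus $\Phi$ is a smooth positive function on the aspherical
manifold $Y/\Gamma$.

We claim that $\Phi$ tends to zero at infinity. Let $\gamma_0o$ be a point
of the orbit nearest to $x$. For every $\gamma$ we have
$\rho(\gamma_0o,\gamma o)\le2\rho(x,\gamma o)$. Write $s=2s'+\varepsilon$ with
$s'>\delta$ and $\varepsilon>0$. Then
\begin{equation}\label{proper}
\sum_\gamma\e^{-s\rho(x,\gamma o)}\le
\e^{-\varepsilon\rho(x,\Gamma o)}\sum_\gamma\e^{-s'\rho(o,\gamma o)} .
\end{equation}
This proves the claim. Hence $\varphi=-\log\Phi$ is proper and bounded below
on $Y/\Gamma$.

Fix $x\in Y$ and move its first component to the base point of $X_{p,q}$ by
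an isometry. Let $x_{z_\gamma}$ be the first component of $\gamma o$ in these
coordinates, and put $w_\gamma=\e^{-sF(x,\gamma o)}$. By Lemma~\ref{deriv},
for $y$ tangent to $Y_1$,
\[
\operatorname{Hess}_x\Phi(y,y)=
s\sum_\gamma w_\gamma\bigl(s\ip{z_\gamma}y^2-H(z_\gamma,y)\bigr).
\]
Suppose that $\operatorname{Hess}_x\Phi\ge0$ on a subspace $\tau$ of $T_xY$.
Proposition~\ref{index}, applied to the intersection of $\tau$ with the
tangent space of $Y_1$, gives $\dim\tau\le r$. Since
$\operatorname{Hess}\varphi\ge-\Phi^{-1}\operatorname{Hess}\Phi$, the Hessian
of $\varphi$ is positive definite on a subspace of codimension at most $r$
at every point.

This property is open in the strong $C^2$ topology, and Morse functions are
dense. So it holds for some Morse function that differs from $\varphi$ by
at most $1$. This function is proper and bounded below, and its critical
points have index at most $r$. By \cite[Theorem~3.5]{Mi}, $Y/\Gamma$ has the
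homotopy type of a CW complex of dimension at most $r$.
\end{proof}

For a discrete linear group $\Gamma$, let $\delta(\Gamma)$ be the infimum of
those $s>0$ for which
$\sum_\gamma\exp\bigl(-\frac s2\sum_i|\log\sigma_i(\gamma)|\bigr)$ converges.

\begin{corollary}\label{lincor}
Let $\Gamma$ be discrete and torsion-free. If $\Gamma\subset\OO(p,q)$, then
$\gd\Gamma\le p(1+2\delta(\Gamma))$. If $\Gamma\subset\mathrm{GL}(N,\bbR)$,
then $\gd\Gamma\le N(1+\delta(\Gamma))$.
\end{corollary}

\begin{proof}
For the first assertion take $Y_1=X_{p,q}$ and let $Y_2$ be a point. For the
second, use the embedding $g\mapsto(g,(g^T)^{-1})$ into $\OO(N,N)$, which
halves $\delta$.
\end{proof}

\begin{remark}\label{sharp}
Neither term of $p+2p\delta$ can be decreased. A diagonalizable discrete
subgroup $\bbZ^p$ has $\delta=0$ and dimension $p$. A product of $p$
parabolic subgroups $\bbZ^r\subset\OO(1,r+1)$ has $\delta=r/2$ and dimension
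$pr=2p\delta$, with $r$ arbitrarily large.
\end{remark}

\section{Growth of properly discontinuous groups}

Let $\Gamma$ be a properly discontinuous group of affine transformations of
$V=\bbR^n$. Passing to a subgroup of finite index, we assume that $\Gamma$
lies in the identity component $G$, in the usual topology, of its Zariski
closure. Write $G=(ST)\ltimes U$. Here $U$ is the unipotent radical, $S$ is
connected semisimple, and $T$ is the connected centre of the reductive
group $ST$. This group fixes a point, which we take as the origin. By
\cite{Mo}, it is closed under transposition for some scalar product on $V$.
Let $\fs=\mathfrak k\oplus\fp$ be the corresponding Cartan decomposition of
the Lie algebra of $S$. Let $\fa\subseteq\fp$ be a Cartan subspace and
$\fa^+$ a closed Weyl chamber.

Choose a composition series of the $G$-module $V$ and split it
orthogonally. For $g=ust\in G$ the operator $\hat g$ is then block
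triangular, with diagonal part $st\oplus1$. On each composition factor $t$
acts as a positive scalar times an orthogonal map. The logarithms of these
scalars define a homomorphism $\theta$ of $G$ to a Euclidean space.

Let $\bar g=\Ad(s)\in\bar S=\Ad(S)$, and let $\bar\Gamma$ be the image of
$\Gamma$. It is Zariski dense in $\bar S$. By Auslander's theorem
\cite[Theorem~8.24]{Ra}, the image of a discrete group modulo a closed
connected solvable normal subgroup has closure with solvable identity
component. For $\bar\Gamma$, the Lie algebra of this component is an ideal
of $\fs$ by Zariski density. Hence it is zero and $\bar\Gamma$ is
\emph{discrete}. The kernel $P$ of $\Gamma\to\bar\Gamma$ is a discrete
subgroup of a solvable Lie group with finitely many components, so it is
polycyclic.

Let $\mu(g)\in\fa^+$ be the Cartan projection of $\bar g$, so that
$\bar g\in K\e^{\mu(g)}K$, where $K$ is the maximal compact subgroup of
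$\bar S$. Recall that $|\mu(fgh)-\mu(g)|\le|\mu(f)|+|\mu(h)|$ and
$\mu(g^{-1})=\iota\mu(g)$, where $\iota$ is the opposition involution. As in
\cite{BK}, for a real $\fs$-module $W$ put
\[
\rho_W(a)=\tfrac12\sum_\lambda|\lambda(a)|,\qquad a\in\fa,
\]
where the sum is over the weights of $\fa$ in $W$, with multiplicity. The
function $\rho_V$ is an $\iota$-invariant norm on $\fa$.

The next lemma is the generic product of Quint \cite{Qu}; we include a
proof.

\begin{lemma}\label{product}
There exist a finite set $\mathcal F\subset\Gamma$, a constant $\kappa$, and
for all $g,h\in\Gamma$ an element $f\in\mathcal F$ depending only on
$\bar g,\bar h$, such that $g*h=gfh$ has the following properties.
\begin{itemize}
\item[\rm(a)] $|\mu(g*h)-\mu(g)-\mu(h)|\le\kappa$.
\item[\rm(b)] For each $R$ there is $N_R$ such that, for all $a\in\fa^+$ and
$x\in\bar\Gamma$, at most $N_R$ pairs $(\bar g,\bar h)$ satisfy
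$|\mu(g)-a|\le R$ and $\overline{g*h}=x$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N^-ZN^+$ be the open Bruhat cell of $\bar S$, where $Z$ is the
centralizer of $\fa$. It is Zariski open. So for all $l,k'\in K$ there is
$f\in\Gamma$ with $l\bar fk'=n^-zn^+$ in this cell. Since $K\times K$ is
compact, we can take $f$ in a fixed finite set and $n^\pm,z$ in fixed
compact sets. For $\bar g=k\e^al$ and $\bar h=k'\e^bl'$ with $a,b\in\fa^+$,
we get
\begin{equation}\label{factor}
\overline{gfh}=u\,\e^{a+b}v,\qquad \bar g=u\,\e^a(n^-)^{-1}l ,
\end{equation}
where $u=k\e^an^-\e^{-a}$ and $v=z\e^{-b}n^+\e^bl'$ are bounded. This proves
(a).

For (b) we use the following fact: \emph{if $y_j$ and $\e^{-c_j}y_j\e^{c_j}$
are bounded in $\bar S$, and $a_j,\,c_j-a_j\in\fa^+$, then
$\e^{-a_j}y_j\e^{a_j}$ is bounded.} It suffices to find a bounded
subsequence. We may assume that $y_j\to y$ and that each simple root is
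either bounded on $c_j$ or tends to infinity. After bounded changes of
$a_j$ and $c_j$, the roots of the first kind vanish on both.

Let $\fn$ be the sum of the root spaces for the roots that tend to
$+\infty$ on $c_j$. Let $\fn^-$ be the opposite sum and $Q$ the normalizer
of $\fn$. On $\Lambda^{\dim\fn}\fs$, the operators $\e^{c_j}/\|\e^{c_j}\|$
converge to the orthogonal projection onto the line $\Lambda^{\dim\fn}\fn$.
Since $y_j\e^{c_j}$ equals $\e^{c_j}$ times a bounded element, $y$ preserves
this line. Thus $y\in Q$, and for large $j$ we have $y_j=\exp(\xi_j)q_j$ with
bounded $\xi_j\in\fn^-$ and $q_j\in Q$. Conjugation by $\e^{-c_j}$ or
$\e^{-a_j}$ keeps $q_j$ bounded. Hence $\Ad(\e^{-c_j})\xi_j$ is bounded. As
$0\le\beta(a_j)\le\beta(c_j)$ for all positive roots $\beta$, so is
$\Ad(\e^{-a_j})\xi_j$. The fact follows.

Now let two pairs as in (b) have the same product. Write (\ref{factor}) for
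each of them, with factors $u$ and $u'$, and put $c=\mu(g)+\mu(h)$. By (a),
the corresponding vector for the second pair is within $2\kappa$ of $c$.
Therefore $y=u^{-1}u'$ and $\e^{-c}y\e^c$ are bounded, and so is
$\e^{-\mu(g)}y\e^{\mu(g)}$. By (\ref{factor}), $\bar g^{-1}\bar g'$ lies in a
compact set depending only on $R$. Since $\bar\Gamma$ is discrete, there are
boundedly many possibilities for $\bar g$. Finally, $\bar g$ and $f$
determine $\bar h$.
\end{proof}

The following proposition is a packing argument in the spirit of Ruelle's
entropy inequality \cite{Ru}. Long words are used so that the unipotent
radical contributes only polynomial factors.

\begin{proposition}\label{growth}
There is $C$ such that for all $a\in\fa^+$
\[
\#\{\bar\gamma\in\bar\Gamma\colon\ |\mu(\gamma)-a|\le1\}\le C\e^{\rho_V(a)} .
\]
Consequently, $\sum_{\bar\gamma\in\bar\Gamma}\e^{-s\rho_V(\mu(\gamma))}<\infty$
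for all $s>1$.
\end{proposition}

\begin{proof}
Let $A\subset\Gamma$ contain one lift of each element being counted; we may
assume that $A$ is nonempty. Below, the positive constants
$c,C_0,C_1,\dots$ do not depend on $a$. The constants $M,M_1,\dots$ may
depend on $a$ and $A$. None of them depends on the words considered.

\emph{The words.} For a sequence of pairs $(g_i,h_i)\in A\times A$ put
\[
w_0=1,\qquad w_i=(g_i*h_i^{-1})*w_{i-1},\qquad
\vartheta_i=\theta(g_i)-\theta(h_i).
\]
Call the sequence admissible if
$\ip{\vartheta_i}{\vartheta_1+\dots+\vartheta_{i-1}}\le0$ for all $i$.
Interchanging $g_i$ and $h_i$ changes the sign of $\vartheta_i$, so there are
at least $|A|^2/2$ choices at each step. Put $b=a+\iota a$. By
Lemma~\ref{product}(a), $\mu(g_i*h_i^{-1})$ is within $\kappa+2$ of $b$. By
Lemma~\ref{product}(b), applied twice at each step, the admissible
sequences of length $j$ give at least
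\begin{equation}\label{count}
(c|A|^2)^j
\end{equation}
distinct elements $w_j$.

Write $w_i=x_i\cdots x_1$, where the letters $x_i=w_iw_{i-1}^{-1}$ lie in the
finite set $A\mathcal FA^{-1}\mathcal F$. Admissibility gives
$|\vartheta_1+\dots+\vartheta_i|^2\le|\vartheta_1|^2+\dots+|\vartheta_i|^2$.
Hence
\begin{equation}\label{drift}
|\mu(x_i)-b|\le C_1,\qquad|\mu(w_i)-ib|\le C_1i,\qquad
|\theta(w_i)|\le C_1i+M_1\sqrt i .
\end{equation}

\emph{Their singular values.} Let $\lambda_1\ge\dots\ge\lambda_n$ be the
eigenvalues of $b$ on $V$; their sum is zero. Let $\omega_k$ and
$\hat\omega_k$ be the sums of the $k$ largest eigenvalues of $b$ on $V$ and on
$\hat V$. These sums are nonnegative. We claim that
\begin{equation}\label{ext}
\begin{gathered}
M^{-1}\e^{i(\omega_k-C_0)}\le\|\Lambda^kL(w_i)\|\le M\e^{i(\omega_k+C_0)},\\
\|\Lambda^k\hat w_i\|\le M\e^{i(\hat\omega_k+C_0)} .
\end{gathered}
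\end{equation}
The norm of a block triangular operator is at least that of its diagonal
part. So the lower bound follows from (\ref{drift}).

For the upper bounds, write each letter, acting on the exterior power, as
the sum of its diagonal and strictly triangular parts, and expand the
product. A nonzero term has at most $\nu$ strictly triangular factors, where
$\nu$ depends only on $n$. There are at most $(i+1)^\nu$ such terms. The
strictly triangular factors have norm at most $M_2$, and they separate at
most $\nu+1$ runs of diagonal factors. The $S$-parts of these runs are
estimated letter by letter, using the first inequality in (\ref{drift}).
The $T$-part of a run is controlled by a difference
$\theta(w_l)-\theta(w_{l'})$ with $l,l'\le i$, hence by the third inequality.
This proves (\ref{ext}). In particular,
\begin{equation}\label{sing}
\sigma_l(L(w_i))\ge M^{-2}\e^{i(\lambda_l-2C_0)},\qquad l=1,\dots,n .
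\end{equation}

\emph{A point that does not move far.} Put $\ell=4C_0+1$. There is
$t\in\{0,\ell,\dots,n\ell\}$ such that no $\lambda_l$ lies in $(t,t+\ell]$.
Let $k<n$ be the number of $\lambda_l$ greater than $t$, and put
$\beta=t+2C_0$. Note that $\beta$ is bounded independently of $a$. We have
$\hat\omega_{k+1}\le\omega_k+t$. So (\ref{ext}) and (\ref{sing}) give
\begin{equation}\label{gap}
\frac{\|\Lambda^{k+1}\hat w_i\|}{\|\Lambda^kL(w_i)\|}\le M^2\e^{i\beta},
\qquad\sigma_k(L(w_i))\ge M^{-2}\e^{i(\beta+1)}\quad\text{if }k>0 .
\end{equation}

Let $E_i$ be the span of the first $k$ right singular vectors
$e_1,\dots,e_k$ of $L(w_i)$. Put $y_0=0$, and let $y_i$ minimize $|w_iy|$ over
$y\in y_{i-1}+E_i$. The image of $(y_{i-1},1)\wedge e_1\wedge\dots\wedge e_k$
under $\hat w_i$ has norm $(1+|w_iy_i|^2)^{1/2}\|\Lambda^kL(w_i)\|$. Therefore
\begin{equation}\label{image}
|w_iy_i|\le M^2\e^{i\beta}(1+|y_{i-1}|).
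\end{equation}
If $k=0$, then all $y_i$ are zero. Otherwise $L(w_i)(y_{i-1}-y_i)$ is the
orthogonal projection of $w_iy_{i-1}=x_i(w_{i-1}y_{i-1})$ onto $L(w_i)E_i$.
By (\ref{gap}) and (\ref{image}),
\[
|y_i-y_{i-1}|\le\frac{M_3(1+|w_{i-1}y_{i-1}|)}{\sigma_k(L(w_i))}
\le M_4\e^{-i}\bigl(1+\max_{l<i}|y_l|\bigr).
\]
Since $\prod(1+M_4\e^{-i})$ converges, in both cases $|y_i|\le M_5$ and
$|w_iy_i|\le M_5\e^{i\beta}$.

\emph{Packing.} Let $B$ be the closed ball of radius $M_5+1$ about the
origin. The set $w_jB$ contains an ellipsoid with centre $w_jy_j$ and
semiaxes $\min(1,\sigma_l(L(w_j)))$. This ellipsoid lies in the ball of
radius $M_5\e^{j\beta}+1$. The negative $\lambda_l$ sum to $-\rho_V(b)$, so by
(\ref{sing}) its volume is at least
$M_6^{-1}\e^{-j(\rho_V(b)+2nC_0)}$. By proper discontinuity, no point lies in
more than $M_7$ of the sets $\gamma B$, $\gamma\in\Gamma$. Thus (\ref{count})
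implies
\[
(c|A|^2)^j\,\e^{-j(\rho_V(b)+2nC_0)}\le M_8\,\e^{jn\beta}.
\]
Taking $j$th roots and letting $j\to\infty$, we get
$|A|^2\le C_2\e^{\rho_V(b)}\le C_2\e^{2\rho_V(a)}$.

The last assertion follows by summing over a maximal $1$-separated subset
of $\fa^+$, because $\rho_V$ is a norm.
\end{proof}

\section{The semisimple part}

To apply Theorem~\ref{linear} we need an orthogonal module with few negative
squares. For a complex $\fs$-module $E$, let $m(E)$ be the dimension of the
sum of its nonzero $\fa$-weight spaces, and put
$\varepsilon(E)=m(E)/\dim E$.

We use one consequence of the classical list of irreducible modules of
small dimension (see \cite{AVE}). Let $\Delta$ be the root system of a
complex simple Lie algebra. \emph{A nontrivial irreducible module of
dimension less than $|\Delta|/3$ is the standard module of a classical
algebra, or its dual.}

\begin{lemma}\label{modules}
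Let $\fs$ be a real simple Lie algebra and $E$ an irreducible complex module
with $0<\varepsilon(E)<1/3$. Then $E$ has an invariant nondegenerate
Hermitian form with $m(E)/2$ negative squares, or $\dim\fp\le9m(E)$.
\end{lemma}

\begin{proof}
Extend $\fa$ to a Cartan subalgebra of $\fs_\bbC$, with root system $\Delta$.
In this proof, weights are taken for this Cartan subalgebra. Since $E$ has
no invariant vectors, the simple root operators embed its zero weight space
in the sum of the weight spaces of the simple roots. The same holds for
their negatives. So the nonzero weights account for at least $2/3$ of
$\dim E$.

Let $\Delta'$ be a Weyl orbit of roots, and let $\phi$ be the proportion of
its elements that do not vanish on $\fa$. Let $\Omega$ be a Weyl orbit of
weights not orthogonal to $\Delta'$. Choose a nonorthogonal pair
$(\nu,\alpha)\in\Omega\times\Delta'$ uniformly at random. Then $\alpha$ is
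uniform in $\Delta'$, while $\nu$ and its reflection $s_\alpha\nu$ are both
uniform in $\Omega$. If $\alpha$ does not vanish on $\fa$, then $\nu$ and
$s_\alpha\nu$ cannot both vanish there. Hence the proportion of weights of
$\Omega$ that do not vanish on $\fa$ is at least $\phi/2$.

If $\fs_\bbC$ is not simple, then no root vanishes on $\fa$. This gives
$\varepsilon(E)\ge1/3$, contrary to the assumption. So $\fs_\bbC$ is simple,
and every orbit of roots spans the dual of the Cartan subalgebra. Taking
the orbit with the largest $\phi$, we get
\[
\varepsilon(E)\ge\phi/3,\qquad
\dim\fp\le\#\{\alpha\in\Delta\colon\ \alpha|_\fa\ne0\}\le\phi|\Delta| .
\]
If $\dim E\ge|\Delta|/3$, then $\dim\fp\le9m(E)$.

Otherwise $E$ is a standard module or its dual. For
$\mathfrak{sl}(l,\bbR)$, $\mathfrak{sl}(l,\mathbb H)$, $\mathfrak{sp}(2l,\bbR)$
and $\mathfrak{so}^*(2l)$, when noncompact, such a module has
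$\varepsilon(E)\ge1/2$. There remain $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$
and $\mathfrak{sp}(p,q)$ with $p\le q$. Here $m(E)=2p,\,2p,\,4p$, and the
standard Hermitian form has $p,\,p,\,2p$ negative squares, respectively.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely generated properly discontinuous group of affine
transformations of $\bbR^n$. There exist a subgroup $\Gamma_0$ of finite
index and a polycyclic normal subgroup $P$ of $\Gamma_0$ with the following
properties.
\begin{itemize}
\item[\rm(a)] If $L(\Gamma)$ preserves a nondegenerate quadratic form of
signature $(p,q)$, then $\gd(\Gamma_0/P)\le3p$.
\item[\rm(b)] If each $L(\gamma)$, $\gamma\in\Gamma$, has at most $m$
eigenvalues off the unit circle, then $\gd(\Gamma_0/P)\le14m$.
\end{itemize}
\end{theorem}

\begin{proof}
We use the notation of Section~3. By Selberg's lemma, after passing to a
subgroup of finite index we may also assume that $\bar\Gamma=\Gamma/P$ is
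torsion-free. It acts properly discontinuously on the symmetric space $Y$
of $S$.

We use the Karpelevich--Mostow theorem \cite{Mo}: a connected semisimple
subgroup of $\OO(p,q)$ has a totally geodesic orbit in $X_{p,q}$, which is a
copy of its symmetric space. If $W=\bbR^{p,q}$ is the corresponding module,
then on this orbit $\rho(o,go)=\rho_W(\mu(g))$.

(a) Here $S\subseteq\OO(p,q)$. By Proposition~\ref{growth},
Theorem~\ref{linear} applies with $Y_1=Y$, with $Y_2$ a point, and with
$\delta=1$. It gives $\gd\bar\Gamma\le3p$.

(b) The diagonal parts of the elements of $[\Gamma,\Gamma]$ form a Zariski
dense subgroup of $S$. By Benoist's theorem \cite{Be}, the smallest closed
cone containing the Jordan projections of such a subgroup has nonempty
interior in $\fa$. So one of these projections lies in the kernel of no
nonzero weight of $V$. Hence $m(V_\bbC)\le m$.

Let $\fs_i$ be the simple ideals of $\fs$. Decompose $V_\bbC$ into irreducible
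modules $E=\bigotimes E_i$, where $E_i$ is an irreducible $\fs_i$-module.
Call $E$ \emph{sparse} if $\varepsilon(E)<1/3$. Since
$1-\varepsilon(E)=\prod(1-\varepsilon(E_i))$, a sparse summand satisfies
$\varepsilon(E_i)<1/3$ for all $i$, and
\begin{equation}\label{sumeps}
\sum_i\varepsilon(E_i)\le-\log(1-\varepsilon(E))\le\tfrac32\varepsilon(E).
\end{equation}
If $\varepsilon(E_i)=0$, then $E_i$ has an invariant positive definite form.
Call $i$ \emph{exceptional} if, for some sparse summand $E$, the module
$E_i$ has no invariant nondegenerate Hermitian form with $m(E_i)/2$ negative
squares. Let $\fs''$ be the sum of the exceptional ideals and $\fs'$ the sum
of the others. Let $Y=Y_1\times Y_2$ and $\fa=\fa'\oplus\fa''$ correspond to
$\fs=\fs'\oplus\fs''$. By Lemma~\ref{modules},
\begin{equation}\label{dimtwo}
\dim Y_2\le9\sum_{E\text{ sparse}}\dim E
\sum_{i\text{ exceptional}}\varepsilon(E_i).
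\end{equation}

We now construct a Hermitian $\fs'$-module $W$. On a sparse summand $E$ take
the tensor product of the forms above, using arbitrary positive definite
forms on the exceptional factors. It is $\fs'$-invariant, and the number of
its negative squares is at most
\[
\tfrac12\dim E\sum_{i\text{ not exceptional}}\varepsilon(E_i).
\]
To each summand $E$ that is not sparse, add its conjugate dual. The sum has
an invariant form with $\dim E\le3m(E)$ negative squares. Let $W$ be the
direct sum of all these modules, and let $N$ be the total number of negative
squares.

As a real module, $W$ is orthogonal with $p=2N$ negative squares. It
contains $V_\bbC$, so $\rho_W\ge2\rho_V$ on $\fa'$. Let $W'$ be a multiple of
the adjoint module of $\fs''$, with the Killing form, so large that
$\rho_{W'}\ge2\rho_V$ on $\fa''$. These modules give totally geodesic
embeddings of $Y_1$ and $Y_2$, for which
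$\rho(o,\gamma o)\ge2\rho_V(\mu(\gamma))$. By Proposition~\ref{growth},
Theorem~\ref{linear} applies with $\delta=1/2$. Therefore
\[
\gd\bar\Gamma\le4N+\dim Y_2 .
\]
A summand that is not sparse contributes at most $12m(E)$ to the right side.
By (\ref{sumeps}) and (\ref{dimtwo}), a sparse one contributes at most
$9\dim E\sum_i\varepsilon(E_i)\le\frac{27}2m(E)$. Summing over $E$ proves (b).
\end{proof}

\begin{corollary}\label{closed}
Let $M=\bbR^n/\Gamma$ be a closed complete affine manifold. Put $d=14m$,
with $m$ as in Theorem~\ref{main}, or put $d=3p$ if $M$ has a parallel metric
of signature $(p,q)$. Then $\Gamma$ has a polycyclic normal subgroup of
Hirsch length at least $n-d$. If $n>d$, then $\Gamma$ has an infinite
abelian normal subgroup, and the simplicial volume and all $L^2$-Betti
numbers of $M$ vanish.
\end{corollary}

\begin{proof}
In the proof of Theorem~\ref{main} we may take $\Gamma_0$ normal in $\Gamma$.
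Then $P$ is normal in $\Gamma$ too, since the kernel of $G\to\bar S$ is
preserved by all automorphisms of the Lie group $G$. The group $P$ is
torsion-free and polycyclic, so its cohomological dimension is its Hirsch
length $h$. Thus
\[
n=\operatorname{cd}\Gamma_0\le h+\operatorname{cd}(\Gamma_0/P)\le h+d .
\]
If $n>d$, then $P\ne1$, and the last nontrivial term of its derived series
is an infinite abelian normal subgroup of $\Gamma$. The $L^2$-Betti numbers
of a group with an infinite amenable normal subgroup vanish \cite{CG}.

Finally, a map which is surjective on fundamental groups with amenable
kernel preserves the $\ell^1$-seminorm on real homology \cite{Gr}. Apply this
to the map from the oriented finite cover $\bbR^n/\Gamma_0$ to a classifying
space of $\Gamma_0/P$ of dimension less than $n$. The fundamental class goes
to zero, so the simplicial volume vanishes.
\end{proof}

\noindent
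The vanishing of the simplicial volume was proved in \cite{BCL} for closed
aspherical affine manifolds whose holonomy is injective and contains a
nontrivial translation. Corollary~\ref{closed} needs no translations. This
matters because a simply transitive group may contain none; see
\cite[Section~3]{Gi}.

\begin{remark}
The linear order of both bounds in Theorem~\ref{main} is optimal. A product
of $p$ Margulis groups acts properly discontinuously on $\bbR^{p,2p}$, with
$m=2p$. Its subgroups of finite index have geometric dimension $p$ and no
nontrivial solvable normal subgroups.
\end{remark}

\begin{remark}
The factor $2$ in front of $\delta$ enters only through (\ref{proper}). If
$\sum_{\bar\gamma}\e^{-s\rho(x,\gamma o)}$ is bounded in $x$ for every $s>1$,
the same proof gives $2p$ instead of $3p$ in Theorem~\ref{main}(a). This is
less than $p+q$ whenever $p<q$. We do not know whether this boundedness
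holds for closed manifolds. By Remark~\ref{sharp}, the factor cannot be
removed for general discrete groups.
\end{remark}

\end{document}
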